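# Polynomial-Time Clustering of Log-Concave Mixtures and Certificates of Anti-Concentration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the clustering of high-dimensional mixtures whose components are arbitrary, unknown log-concave distributions. When all weights are at least $\alpha$, we give an algorithm that runs in time $d^{\mathrm{poly}(1/\alpha)}$ and tolerates adversarial outliers. It requires only that the Gaussians matching the first two moments of the components be separated, in a sense that is affine invariant and free of the dimension. Earlier polynomial-time guarantees of this kind were confined to affine images of rotationally invariant laws. The algorithm fits far more Gaussians than there are components and then groups them. The main step in the analysis is a proof that every log-concave distribution has a sum-of-squares certificate of anti-concentration whose degree does not depend on the dimension. The same argument gives polynomial-time list decoding of means, covariances and regression coefficients for all log-concave distributions.

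## 1 Introduction

Mixture models are the usual setting for provable clustering, and most of what is known about them concerns Gaussian components. Log-concave distributions are the standard nonparametric extension. They include Gaussian, Laplace and logistic laws, and the uniform distribution on any convex body. Spectral methods cluster log-concave mixtures when the means are far apart compared with the *largest* standard deviation of a component [1, 20]. This condition depends on the coordinates. It fails for thin parallel clusters, and for clusters that share a centre but differ in shape.

To fix ideas, consider a probability measure on $\mathbb R^d$ of the form
$$\Gamma=\sum_{k=1}^K\pi_k\nu_k,\qquad \pi_k\ge\alpha,\qquad \nu_k\text{ log-concave}.\tag{1}$$
For Gaussian $\nu_k$, Brubaker and Vempala [7] gave an affine-invariant method. Bakshi and Kothari [3] and Diakonikolas, Hopkins, Kane and Karmalkar [11] then showed that small pairwise overlap suffices for robust clustering, in polynomial time for fixed $\alpha$. This raises the question: *does the same kind of separation between means and covariances suffice for arbitrary log-concave components?*

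The obstacle is anti-concentration. A log-concave measure puts little mass on any thin slab, but the algorithms need a proof of this fact that a small semidefinite program can find. Such certificates were introduced for list-decodable regression by Karmalkar, Klivans and Kothari [21] and Raghavendra and Yau [25]. They also underlie the clustering results above and the list-decodable covariance estimator of Ivkov and Kothari [19]. Their construction used rotational invariance. The strongest extension we know is due to Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan [4]. It takes *quasi-polynomial* time, and covers a class that includes anti-concentrated bounded product distributions and uniform distributions on $\ell_p$ balls. Upper bounds on moments can be certified much more generally [12, 24], but they do not exclude mass on a hyperplane. These works leave open whether polynomial-time certificates, clustering and list decoding are possible for all log-concave distributions.

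In this paper we show that they are. The clustering scheme follows an idea of Aragam, Dan, Xing and Ravikumar [2]. They identify a nonparametric mixture by fitting a misspecified Gaussian mixture with $L\gg K$ atoms and grouping the atoms by single linkage. We put this idea to computational use. Our search for the components produces many wrong answers and cannot recognize them. Overfitting allows it to keep them all, and the grouping step removes the wrong ones.

Section 2 collects background. Section 3 gives the certificate, Section 4 constructs the overfitted family of Gaussians, and Section 5 turns that family into a partition. Section 6 discusses limitations. The proofs are in the appendix.

**Contributions.** There are three main results.

1. *Certifiable anti-concentration* (Section 3). For every isotropic log-concave distribution, sum-of-squares of degree $\mathrm{poly}(1/\varepsilon)$ certifies that slabs of width $\mathrm{poly}(\varepsilon)$ contain at most an $\varepsilon$ fraction of a sample (Theorem 3.1).
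2. *List decoding* (Section 4). If an $\alpha$ fraction of the data is log-concave and the rest is arbitrary, then in time $d^{\mathrm{poly}(1/\alpha)}$ we find a list of Gaussians, one of which approximates the log-concave part in an affine-invariant sense (Theorem 4.1). Neither the error nor the length of the list depends on $d$.
3. *Clustering* (Section 5). Separated mixtures of the form (1) can be clustered in time $d^{\mathrm{poly}(1/\alpha)}$, with $K$ unknown and an $\alpha/10$ fraction of the data corrupted (Theorem 5.2).

**Overview.** The procedure has four steps:

1. Prune the data repeatedly at random, fitting a Gaussian to each well-behaved subset that arises;
2. Let each observation vote for one of these Gaussians, which defines an overfitted mixing measure;
3. Discard atoms with little mass nearby and group the others by single linkage;
4. Label each point of $\mathbb R^d$ by the group nearest to its vote.

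The difficult case in step 1 is a component that is much thinner, in an unknown direction, than the data around it. The certificate lets us find such a direction. To obtain the certificate, we reveal a log-concave vector gradually through Gaussian noise. Every posterior along the way is log-concave, and so has a certifiable fourth-moment bound. Integrating these bounds over time gives anti-concentration.

## 2 Preliminaries

The letters $C,c$ denote positive universal constants that may change between occurrences. Throughout, $\alpha,\varepsilon\in(0,1/2]$. For a finite multiset $T$, $\mathbb E_T$ is the average over $T$. Inequalities between matrices are in the semidefinite order. We use exact real arithmetic, and we regard eigenvalue problems and semidefinite programs as solvable in time polynomial in their size.

### 2.1 Log-concave measures

A probability measure is *log-concave* if it has a log-concave density. It is *isotropic* if it has mean zero and identity covariance. We use three facts about a log-concave $\nu$ with covariance $\Sigma$. Norms are those of $L^p(\nu)$.

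- **(F1)** There is a universal $\psi\ge1$ such that $\operatorname{Var}_\nu f\le\psi\,\mathbb E_\nu\langle\Sigma\nabla f,\nabla f\rangle$ for all smooth $f\in L^2(\nu)$.
- **(F2)** If $\ell\ne0$ is affine and $s>0$, then $\nu(|\ell|\le s\|\ell\|_2)\le Cs$.
- **(F3)** If $f$ is a polynomial of degree at most two, then $\|f\|_p\le Cp^2\|f\|_2$ for $p\ge2$. Hence $\nu(|f|>Cs^2\|f\|_2)\le e^{-s}$ for $s\ge1$.

Fact (F1) is the Kannan–Lovász–Simonovits conjecture, proved in 2026; see [5, 6]. For (F2) and (F3) see Carbery and Wright [9]. We put $\kappa=1+4\psi$.

### 2.2 Gaussian approximations and separation

The *moment matrix* of $\nu$ is $M(\nu)=\mathbb E_\nu[(1,X)(1,X)^\top]$. It represents the quadratic form $\ell\mapsto\mathbb E_\nu\ell^2$ on affine functions. We identify a Gaussian with its moment matrix and, as in [8], use the metric
$$\rho(M,M')=\big\|\log(M^{-1/2}M'M^{-1/2})\big\|_F .$$

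**Definition 2.1 (Separation).** The mixture (1) is *$\Delta$-separated* if $\rho(M(\nu_j),M(\nu_k))>\Delta$ whenever $j\ne k$.

**Definition 2.2 (Closeness).** For $r\ge2$, a measure $\nu$ is *$r$-close* to a Gaussian $M$ if
$$\|M^{-1/2}M(\nu)M^{-1/2}-\mathrm{Id}\|_F\le r\qquad\text{and}\qquad M(\nu)\ge M/r .$$

Closeness implies $M(\nu)\le2rM$ and $\rho(M,M(\nu))\le r^2$. Both definitions are invariant under invertible affine maps.

**Example 1 (One direction suffices).** If $\mathbb E_{\nu'}\ell^2>e^\Delta\,\mathbb E_\nu\ell^2$ for some affine $\ell$, then $\rho(M(\nu),M(\nu'))>\Delta$. This covers thin parallel clusters, and concentric clusters with very different widths in one direction.

**Example 2 (Small Gaussian overlap).** Suppose $\rho(M,M')\le\Delta$, and choose coordinates with $M=\mathrm{Id}$. The mean and covariance of $M'$ satisfy $|\mu'|^2\le e^\Delta$, $\Sigma'\ge e^{-\Delta}\mathrm{Id}$ and $\|\Sigma'-\mathrm{Id}\|_F\le(\Delta+1)e^\Delta$. The Kullback–Leibler divergence between the two Gaussians is then bounded in terms of $\Delta$ alone. So a mixture is $\Delta$-separated whenever its moment-matched Gaussians have pairwise total variation distance above a threshold less than one that depends only on $\Delta$.

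**Example 3 (Disjoint supports do not suffice).** The uniform law on $[-1,1]^d$ is an equal mixture of two log-concave laws with disjoint supports, in a different way for each hyperplane through the origin. No method can tell these representations apart. This is why separation is imposed on the Gaussian approximations.

### 2.3 Pseudo-expectations

Fix polynomial constraints $g_i\ge0$ and $h_j=0$ in some indeterminates. Let $\mathcal C_D$ be the closed convex cone generated by the polynomials $q^2g_{i_1}\cdots g_{i_s}$ ($s\ge0$) and $qh_j$ of degree at most $D$. Write $f\preceq g$ if $g-f\in\mathcal C_D$. A *pseudo-expectation of degree $D$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ that is nonnegative on $\mathcal C_D$ and has $\tilde{\mathbb E}1=1$. It satisfies the Cauchy–Schwarz inequality. With $O(n)$ indeterminates and constraints, optimizing over pseudo-expectations is a semidefinite program of size $n^{O(D)}$.

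Relations $\preceq$ can be added and integrated. They can also be multiplied by any $p\succeq0$, and the degrees then add. We use three further standard rules.

- **(S1)** A univariate polynomial $F\ge0$ on $\mathbb R$ is a sum of squares. If $F\ge0$ on $[0,\infty)$, then $F(u)=s_0(u)+us_1(u)$ with $s_0,s_1$ sums of squares, so $F(p)\succeq0$ whenever $p\succeq0$.
- **(S2)** If $p$ is a random polynomial and $F$ is a convex univariate polynomial, then $F(\mathbb Ep)\preceq\mathbb EF(p)$. When $p\succeq0$, convexity on $[0,\infty)$ suffices. This follows from Taylor's formula with integral remainder and (S1) applied to $F''$.
- **(S3)** A nonnegative quadratic form on a finite-dimensional space of functions is a sum of squares of linear forms. Its value at a function whose coefficients are polynomials in the indeterminates is therefore $\succeq0$.

## 3 Certifiable anti-concentration

### 3.1 The certificate

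We use the subset formulation of [4], extended to slabs that need not pass through the origin. Given $x_1,\dots,x_n\in\mathbb R^d$, consider the following constraints on $b\in\mathbb R$, $v\in\mathbb R^d$ and $z\in\mathbb R^n$:
$$b^2\le1,\qquad |v|^2\le1,\qquad z_i^2=z_i,\qquad z_i\big(\delta^2-(b+\langle v,x_i\rangle)^2\big)\ge0 .\tag{2}$$
The variables $z_i$ select points that lie in a slab.

**Theorem 3.1.** *There is a universal $C$ with the following property. Let $\delta=\varepsilon^C$, $D=\lceil\varepsilon^{-C}\rceil$ and $n\ge(2d)^D$. Let $x_1,\dots,x_n$ be i.i.d. from any isotropic log-concave measure on $\mathbb R^d$. With probability at least $1-n^{-1/4}$, every pseudo-expectation of degree $D$ for (2) satisfies*
$$\tilde{\mathbb E}\Big[|v|^2\cdot\frac1n\sum_{i=1}^nz_i\Big]\le\varepsilon .$$

Adding the constraints $|v|^2=1$ and $b=0$ gives a semidefinite program of size $n^{O(D)}$ which certifies that no central slab of half-width $\delta$ contains more than $\varepsilon n$ of the points.

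**Remark 3.1.** A Poincaré inequality for the measure itself cannot imply this theorem. The equal mixture of $N(0,1)$ and a point mass at zero satisfies one. We will apply (F1) to a whole family of conditional distributions.

### 3.2 A martingale inequality

Let $X$ be isotropic and log-concave, let $(Z_t)$ be an independent Brownian motion, and put $Y_t=tX+Z_t$. Write $\mathbb E_t$ for conditional expectation given $(Y_s)_{s\le t}$. This is Eldan's stochastic localization [17], in the filtering form of [16]. We use its standard properties. The conditional density of $X$ is proportional to the original density times $e^{\langle Y_t,x\rangle-t|x|^2/2}$, so it is log-concave. For a polynomial $f$, the process $\mathbb E_tf(X)$ is a continuous martingale with quadratic variation $\int|\operatorname{Cov}_t(f(X),X)|^2dt$. It converges to $f(X)$ in every $L^p$, $p<\infty$.

Fix a starting time $\tau\in(0,1]$ and define
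$$a=\mathbb E_\tau X,\qquad W=(b+\langle v,X-a\rangle)^2,\qquad S=\mathbb E_\tau W .$$
Both $W$ and $S$ are random polynomials in $(b,v)$, and both are sums of squares.

**Proposition 3.2.** *Let $\lambda=4\kappa$, and let $\phi$ be a polynomial of degree at most $N$ with $\phi(u)\ge e^{-u}$ for $u\ge0$. Define $\beta(u)=4u\,\phi(u/\lambda)$ and*
$$\Phi(u)=1-u+\int_0^u(u-s)\phi(s)\,ds,\qquad \Psi(u)=2-2u+\int_0^u(u-s)(4s-s^2)\phi(s)\,ds .$$
*Then for each $y>0$, almost surely and in degree $O(N+1)$,*
$$\mathbb E_\tau\big[(\Psi-\Phi^2-\beta^2)(W/y)\big]\preceq\Psi(S/y).$$

To interpret this, take $\phi(u)=e^{-u}$, so that $\Phi(u)=e^{-u}$ and $\Psi(u)=(2-u^2)e^{-u}$. The function $\Psi-\Phi^2-\beta^2$ equals one at zero and vanishes at infinity. For $y\ll S$, the proposition therefore says that any mass at $W\ll y$ must be matched by proportional mass at $W\asymp y$. Iterating over scales gives a polynomial small-ball bound. Subtracting $a$ makes $X-a$ subgaussian, which allows $e^{-u}$ to be replaced by a polynomial of degree $\mathrm{poly}(1/\varepsilon)$.

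The mechanism is the classical one by which a reverse Hölder inequality along a continuous filtration yields negative moments [22]. What we add is a version in which every step is a sum of squares.

## 4 Overfitting and list decoding

The input is now a multiset of $n$ points, of which only a part is log-concave. Let $c_0\in(0,1]$ be the universal constant in (G2) of Appendix A.3, and set
$$B=\frac4{c_0\alpha},\quad V=8\psi B^2,\quad R_0^2=\frac{1024V}\alpha,\quad H=\frac{640R_0^2}\alpha,\quad h=\frac1{4\sqrt{1+H}},\quad\varepsilon_0=\frac{\alpha^3h^4}{2^{16}B}.$$
Let $\delta$ and $D$ be given by Theorem 3.1 for $\varepsilon_0$. All these parameters lie between $\alpha^C$ and $\alpha^{-C}$.

A *run* starts with $T$ equal to the input. It continues while $|T|\ge\alpha n/4$ and the covariance of $T$ is nonsingular. Each round first changes coordinates so that $T$ is isotropic. It then finds a symmetric $A$ with $\|A\|_F=1$ that maximizes $\operatorname{Var}_Tf$, where $f(x)=x^\top Ax$. Let $p$ and $q$ be the $\lceil\alpha n/16\rceil$-th smallest and largest values of $f$ on $T$. The round ends with one of three steps.

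1. *Split.* If $\operatorname{Var}_Tf>H$ and $q-p>R_0$, toss a fair coin and delete either $\{f\le p\}$ or $\{f\ge q\}$.
2. *Filter.* If $\operatorname{Var}_Tf>H$ and $q-p\le R_0$, delete one point, drawn with probability proportional to $(f(x)-p)^2$.
3. *Record and cut.* If $\operatorname{Var}_Tf\le H$, record the Gaussian with the mean and covariance of $T$, in the original coordinates. Put $m=\lceil\alpha n/8\rceil$ and consider the constraints
$$u_0^2\le B,\quad|u|^2=1,\quad\sum_{x\in T}z_x=m,\quad z_x^2=z_x,\quad z_x\big(\delta^2-(u_0+\langle u,x\rangle)^2\big)\ge0\quad(x\in T).\tag{3}$$
   Find a pseudo-expectation of degree $D$ that minimizes $\sum_x\bar z_x^2$, where $\bar z_x=\tilde{\mathbb E}z_x$. Stop if there is none. Otherwise draw $x_*\in T$ with probabilities $\bar z_x/m$. The matrix $\tilde{\mathbb E}[z_{x_*}uu^\top]/\bar z_{x_*}$ is positive semidefinite with trace one. Draw $e$ from an orthonormal eigenbasis of it, using the eigenvalues as probabilities. Toss a fair coin and delete either $\{\langle e,x\rangle\ge h\}$ or $\{\langle e,x\rangle\le-h\}$.

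The first two steps are a form of the multifilter of [13, 15]. The minimum-norm objective in the third comes from [21, 25]. The algorithm performs $\lceil\exp(\alpha^{-C})\rceil$ independent runs and returns every Gaussian recorded.

**Theorem 4.1.** *There is a universal $C$ with the following property. Let $\nu$ be log-concave, let $n\ge(2d)^{\alpha^{-C}}$, and let $I$ be an i.i.d. sample from $\nu$ with $\alpha n\le|I|\le n$. Suppose the input is any multiset of $n$ points that contains at least half of $I$. The algorithm runs in time $n^{\alpha^{-C}}$ and returns at most $\exp(\alpha^{-C})$ Gaussians. With probability at least $1-\alpha/100$, $\nu$ is $r$-close to one of them, where $r=\alpha^{-C}$.*

The input may be chosen by an adversary who has seen $I$. No bound on the mean or the condition number of $\nu$ is needed. Because the guarantee is multiplicative, it also covers regression.

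**Corollary 4.2.** *In Theorem 4.1, let $\nu$ be the law of $(X,\langle\theta,X\rangle+\xi)$, where $X$ and $\xi$ are independent and log-concave, $\mathbb E\xi=0$ and $\mathbb E\xi^2=\sigma^2$. With the same probability, the least-squares coefficient $\hat\theta$ of one of the returned Gaussians satisfies $\mathbb E\langle\hat\theta-\theta,X\rangle^2\le2r^2\sigma^2$.*

For statistical query algorithms, an exponent polynomial in $1/\alpha$ is necessary for list-decodable regression, even with Gaussian data [14].

## 5 Clustering

Let $G_1,\dots,G_L$ be the Gaussians returned by the algorithm. Many of them may resemble no component. We give them weights and then group them.

### 5.1 The overfitted mixing measure

The likelihood of a misspecified Gaussian need not reflect the true density, so we assign points by pairwise tests.

**Lemma 5.1.** *Let $r\ge2$, $s\ge1$ and $R=Crs^2(s+\log r)$, with $C$ sufficiently large. Suppose $\rho(M,M')>R$. From $M$ and $M'$ one can compute a set $E$, defined by one quadratic inequality, such that for every log-concave $\nu$,*
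$$\nu\text{ is $r$-close to }M\implies\nu(E^c)\le e^{-s},\qquad \nu\text{ is $r$-close to }M'\implies\nu(E)\le e^{-s}.$$

We say that $M$ *beats* $M'$ on $E$, and that $M'$ beats $M$ on $E^c$. Take $s=\log(20L/(\alpha\varepsilon))$, and fix one test for each pair of listed Gaussians at distance greater than $R$. Let $g(x)$ be the first listed Gaussian that is unbeaten at $x$, if there is one. The *overfitted mixing measure* is
$$\Omega=\frac1n\sum_x\delta_{g(x)},$$
where the sum is over the input points at which $g$ is defined.

### 5.2 Grouping the atoms

Call a listed Gaussian *heavy* if the closed $\rho$-ball of radius $R$ around it has $\Omega$-mass at least $\alpha/2$. Group the heavy Gaussians by single linkage, joining two of them when their distance is at most $2R$. This is the grouping step of [2], preceded by the removal of sparse atoms as in robust single linkage [10]. Let $\hat c(x)$ be the group of the heavy Gaussian nearest to $g(x)$. Where $g$ is undefined, $\hat c$ is arbitrary.

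**Theorem 5.2.** *There is a universal $C$ with the following property. Suppose the mixture (1) is $\Delta$-separated with*
$$\Delta=\alpha^{-C}\log^3(1/\varepsilon).$$
*Draw $n\ge(2d)^{\alpha^{-C}}$ points from $\Gamma$, and let an adversary replace up to $\alpha n/10$ of them. Apply the algorithm of Section 4 with parameter $\alpha/2$, and construct $\hat c$ as above. This takes time $n^{\alpha^{-C}}$. With probability at least $0.99$, there are exactly $K$ groups, and they can be numbered so that*
$$\nu_k(\hat c\ne k)\le\varepsilon\qquad\text{for every }k.$$

The Bayes classifier has error no larger than that of $\hat c$. Hence $\hat c$ agrees with the Bayes optimal partition outside a set of $\Gamma$-measure at most $2\varepsilon$. The weights $\Omega$ also shorten the list of Theorem 4.1.

**Corollary 5.3.** *In Theorem 4.1, suppose the input contains all of $I$. After increasing $C$, one can return at most $2/\alpha$ Gaussians such that, with probability at least $0.99$, one of them is within $\rho$-distance $\alpha^{-C}$ of $M(\nu)$.*

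## 6 Discussion

Affine-invariant clustering and list decoding in polynomial time do not require rotational symmetry. Log-concavity suffices, and the algorithm needs no other information about the shapes of the components.

Several quantitative questions remain. The universal exponents are large, and we have not optimized them. Theorem 3.1 uses slabs of width $\varepsilon^C$, although the uncertified bound (F2) holds at width proportional to $\varepsilon$. The threshold $\Delta$ is polynomial in $1/\alpha$ in the metric $\rho$. For separation along a single direction, this amounts to a ratio $\exp(\mathrm{poly}(1/\alpha))$, and it would be useful to reduce that ratio to a polynomial. All three main theorems rely on the recently proved inequality (F1).

Finally, separation in $\rho$ involves only two moments. A cube and a rotated copy of it can be almost disjoint while having the same moment matrix. Clustering such pairs would require overfitting with a family richer than the Gaussians.

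## A Proofs

### A.1 Proof of Proposition 3.2

The first lemma is the fourth-moment case of an argument in [24].

**Lemma A.1.** *Let $\mu$ be log-concave, let $a\in\mathbb R^d$, and put $\ell(x)=b+\langle v,x-a\rangle$. Then $\mathbb E_\mu\ell^4\preceq\kappa(\mathbb E_\mu\ell^2)^2$.*

*Proof.* Apply (F1) and (S3) to $f=\ell^2$, whose gradient is $2\ell v$. This gives
$$\operatorname{Var}_\mu(\ell^2)\preceq4\psi\,\mathbb E_\mu\ell^2\cdot\big(\mathbb E_\mu\ell^2-(\mathbb E_\mu\ell)^2\big)\preceq4\psi(\mathbb E_\mu\ell^2)^2.\qquad\square$$

*Proof of Proposition 3.2.* For $t\ge\tau$ put
$$w=W/y,\qquad m_t=\mathbb E_tw,\qquad q_t=|\operatorname{Cov}_t(w,X)|^2,\qquad\Lambda_t=\frac12\int_\tau^t\phi(m_s)q_s\,ds,$$
and let $\Lambda=\Lambda_\infty$. By (S1), all of these are sums of squares in $(b,v)$, as is the density of $d\Lambda_t$.

For real $(b,v)$, the martingale $m_t$ is bounded in every $L^p$. By the Doob and Burkholder–Davis–Gundy inequalities, all integrals below converge absolutely. Itô's formula gives, for every polynomial $F$,
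$$\mathbb E_tF(w)-F(m_t)=\frac12\,\mathbb E_t\int_t^\infty F''(m_s)q_s\,ds .\tag{4}$$
The coefficients of a polynomial of bounded degree are fixed linear combinations of finitely many of its values. Hence the integrals converge coefficientwise, and the identities we derive are identities of polynomials.

We first bound $\Lambda$ by Garsia's argument [18]. We have $\Phi''=\phi$, and $\Phi(u)\ge e^{-u}>0$ on $[0,\infty)$. Write $\Lambda^2=2\int_\tau^\infty(\Lambda-\Lambda_t)\,d\Lambda_t$, condition the integrand at time $t$, and use (4):
$$\mathbb E_\tau\Lambda^2=2\,\mathbb E_\tau\int_\tau^\infty\big(\Phi(w)-\Phi(m_t)\big)d\Lambda_t\preceq2\,\mathbb E_\tau[\Lambda\Phi(w)]\preceq\tfrac12\mathbb E_\tau\Lambda^2+2\,\mathbb E_\tau\Phi(w)^2 .$$
Therefore
$$\mathbb E_\tau\Lambda^2\preceq4\,\mathbb E_\tau\Phi(w)^2.\tag{5}$$

Next let $Q(u)=4u-u^2/\kappa$. At any time $t\ge\tau$, the vector $a$ is known and the conditional law of $X$ is log-concave. Lemma A.1 gives $\mathbb E_tQ(w)\succeq4m_t-m_t^2$. Since $\Psi''(u)=(4u-u^2)\phi(u)$, identity (4) yields
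$$\mathbb E_\tau[\Lambda Q(w)]=\mathbb E_\tau\int_\tau^\infty\mathbb E_tQ(w)\,d\Lambda_t\succeq\mathbb E_\tau\int_\tau^\infty(4m_t-m_t^2)\,d\Lambda_t=\mathbb E_\tau\Psi(w)-\Psi(m_\tau).\tag{6}$$

Finally, $\beta(u)\ge4u(1-u/\lambda)=Q(u)$ on $[0,\infty)$. Hence
$$\Lambda Q(w)\preceq\Lambda\beta(w)\preceq\Lambda^2/4+\beta(w)^2 .$$
Combine this with (5) and (6), noting that $m_\tau=S/y$. $\square$

### A.2 Proof of Theorem 3.1

We need two lemmas. The first is a weak form of a bound of Klartag and Ordentlich [23].

**Lemma A.2.** *For every polynomial $f$, $\operatorname{Var}(\mathbb E_\tau f(X))\le\psi\tau\operatorname{Var}f(X)$.*

*Proof.* Write $\mathbb E_\tau f(X)-\mathbb Ef(X)=\chi(Y_\tau)$, and let $g(x)=\mathbb E\chi(\tau x+Z_\tau)$. Differentiating the Gaussian density gives $\nabla g(x)=\mathbb E[\chi(\tau x+Z_\tau)Z_\tau]$. By Bessel's inequality, $|\nabla g(x)|^2\le\tau\,\mathbb E\chi(\tau x+Z_\tau)^2$. So (F1) gives $\operatorname{Var}g(X)\le\psi\tau\,\mathbb E\chi(Y_\tau)^2$. Since $\mathbb E\chi(Y_\tau)^2=\operatorname{Cov}(f(X),g(X))$, Cauchy–Schwarz finishes the proof. $\square$

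**Lemma A.3.** *Let $\Theta\ge1$, $\eta\in(0,1)$ and $N=\lceil C\Theta/\eta^2\rceil$, with $C$ sufficiently large. There is a polynomial $\phi$ of degree at most $N$ such that, for all $u\ge0$,*
$$e^{-u}\le\phi(u)\le e^{-u}+\mathcal E(u),\qquad\mathcal E(u)=2\eta+\Big(\frac u{8\Theta N}\Big)^N .$$

*Proof.* Let $U=192\,\Theta N$. Apply Jackson's theorem to the even $1$-Lipschitz function $e^{-s^2}$ on $[-\sqrt U,\sqrt U]$. It gives a polynomial $p$ of degree at most $N$ with $|p(u)-e^{-u}|\le C\sqrt U/N\le\eta$ on $[0,U]$. The extremal growth of Chebyshev polynomials gives $|p(u)|\le2(4u/U)^N$ for $u\ge U$. Thus $|p(u)-e^{-u}|\le\eta+3(4u/U)^N$ for all $u\ge0$. Take $\phi(u)=p(u)+\eta+3(4u/U)^N$. $\square$

*Proof of Theorem 3.1.* Let $\gamma=c\varepsilon$, with $c$ sufficiently small. Put $\omega=34\lambda^2$ and $\varrho=\omega/(1+\omega)$. Let $j_0$ be the least integer with $\varrho^{j_0}\le\gamma$, and set
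$$y_0=\lambda^{-j_0},\qquad\tau=(\gamma y_0)^2,\qquad\Theta=\frac{18}{\tau y_0},\qquad\eta=\gamma\Theta^{-5}.$$
Take $N$ and $\phi$ from Lemma A.3. Then $1/y_0$ and $N$ are at most $\varepsilon^{-C}$. We choose the constant in the theorem so large that $\delta^2\le y_0/4$ and that $D$ exceeds the degree, $O(N)$, of every relation below.

Fix any pseudo-expectation of degree $D$ in $(b,v)$ satisfying $b^2\le1$ and $|v|^2\le1$. For a random polynomial $p$, write $\mathbf E\,p=\tilde{\mathbb E}[\mathbb Ep]$. This functional is nonnegative on squares, so it satisfies Cauchy–Schwarz.

*Step 1: moments.* Let $\zeta=Z_\tau/\tau\sim N(0,\mathrm{Id}/\tau)$. Since $X+\zeta$ is known at time $\tau$, we have $X-a=\mathbb E_\tau\zeta-\zeta$. By (S2), for $j\ge1$,
$$\mathbb ES^j\preceq\mathbb EW^j\preceq3^{2j-1}\big(b^{2j}+2\,\mathbb E\langle v,\zeta\rangle^{2j}\big)\preceq(9j/\tau)^j .$$
Here we used $(2j-1)!!\le j^j$. Cauchy–Schwarz now gives, for $y\ge y_0$ and $0\le j\le2N+4$,
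$$\mathbf E[S(W/y)^j]\le\Theta(\Theta j)^j,\qquad\mathbf E[S(S/y)^j]\le\Theta(\Theta j)^j,\tag{7}$$
with $0^0=1$.

Define $\mathcal H(u)=C_1(1+u)^4(\mathcal E(u)+\mathcal E(u)^2)$, where $C_1$ is a large universal constant. On $[0,\infty)$, this polynomial is at most a constant times the sum of the terms $\eta u^i$ and $u^i(u/(8\Theta N))^j$, over $i\in\{0,4\}$ and $j\in\{N,2N\}$. Since $i+j\le3N$, (7) implies that for $y\ge y_0$,
$$\mathbf E[S\mathcal H(W/y)]+\mathbf E[S\mathcal H(S/y)]\le C\Theta^5(\eta+N^42^{-N})\le C\gamma .\tag{8}$$
The last inequality uses $N\ge\eta^{-2}$.

*Step 2: iteration over scales.* If $\phi(u)$ were $e^{-u}$, then $\Phi,\Psi,\beta$ would equal
$$\Phi_0(u)=e^{-u},\qquad\Psi_0(u)=(2-u^2)e^{-u},\qquad\beta_0(u)=4ue^{-u/\lambda}.$$
Using $\lambda\ge2$ and $x^2/2\le e^x-1$ for $x\ge0$, we get for $u\ge0$
$$\Psi_0-\Phi_0^2-\beta_0^2\ge e^{-u}-17u^2e^{-2u/\lambda}\ge e^{-u}-\omega(e^{-u/\lambda}-e^{-u}).$$
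Because $\mathcal E$ is increasing, we also have $0\le\Phi-\Phi_0\le u^2\mathcal E$, $|\Psi-\Psi_0|\le(4u^3+u^4)\mathcal E$ and $0\le\beta-\beta_0\le4u\mathcal E$. For $C_1$ large enough, the following polynomial inequalities therefore hold on $[0,\infty)$:
$$\Psi-\Phi^2-\beta^2\ge(1+\omega)\phi(u)-\omega\phi(u/\lambda)-\mathcal H(u),\qquad u\Psi(u)\le1+u\mathcal H(u).$$

Let $F(y)=\mathbf E[S\phi(W/y)]$. Multiply the inequality of Proposition 3.2 by $S$, which is known at time $\tau$, and apply $\mathbf E$. By (S1) and (8),
$$(1+\omega)F(y)\le\omega F(\lambda y)+y+C\gamma\qquad(y\ge y_0).$$
Since $\mathbb ES=b^2+|v|^2-\mathbb E\langle v,a\rangle^2\preceq2$ and $\phi\le1+\mathcal H$, we have $F(1)\le2+C\gamma$. Iterating over $y=\lambda^{-1},\dots,\lambda^{-j_0}$ and using $\lambda\varrho\ge2$, we obtain
$$F(y_0)\le2\varrho^{j_0}+\sum_{j=1}^{j_0}\varrho^{j_0-j}\lambda^{-j}+C\gamma\le C\gamma .\tag{9}$$

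*Step 3: a bound for each data point.* Suppose $X=x$, and let $z$ satisfy the constraints (2) for the point $x$. Since $W\preceq2(b+\langle v,x\rangle)^2+2\langle v,a\rangle^2$, we have $zW\preceq2\delta^2z+2\langle v,a\rangle^2$. Also $\phi(u)\ge\max(0,1-u)$ on $[0,\infty)$. Hence
$$\phi(W/y_0)\succeq z(1-W/y_0)\succeq z/2-2\langle v,a\rangle^2/y_0 .\tag{10}$$
Put $\Xi=\mathbb E_\tau\langle v,X\rangle^2-|v|^2$, so that $S=b^2+|v|^2+\Xi-\langle v,a\rangle^2$. This identity gives
$$S\preceq2+\Xi,\qquad z|v|^2\preceq zS+\gamma+\Xi^2/\gamma+\langle v,a\rangle^2 .$$
Multiply (10) by $2S$ to bound $zS$, and average over the Brownian motion. The result is $z|v|^2\preceq P_x(b,v)$, where
$$P_x=\mathbb E\Big[\,2S\phi(W/y_0)+\frac{4(2+\Xi)\langle v,a\rangle^2}{y_0}+\gamma+\frac{\Xi^2}\gamma+\langle v,a\rangle^2\ \Big|\ X=x\Big].$$
Lemmas A.1 and A.2, with (S2) and (S3), give
$$\mathbf E\langle v,a\rangle^2\le\psi\tau,\qquad\mathbf E\,\Xi^2\le\kappa\psi\tau,\qquad\mathbf E\langle v,a\rangle^4\le\kappa .$$
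In particular $\mathbf E[\Xi\langle v,a\rangle^2]\le C\sqrt\tau$. By (9) and the choice of $\tau$,
$$\tilde{\mathbb E}[\mathbb EP_X]\le C\gamma .\tag{11}$$

*Step 4: sampling.* Let $\|p\|$ be the sum of the absolute values of the coefficients of $p$. This norm is submultiplicative. Since $|\phi|\le4$ on $[0,1]$, we have $\|\phi\|\le C^N$. By (F3) and Jensen's inequality, $\mathbb E\|P_X\|^2\le(dN/y_0)^{CN}$. The polynomial $P_X$ has at most $(2d)^{CN}$ monomials. Bounding the variance of each coefficient gives
$$\mathbb E\Big\|\frac1n\sum_iP_{x_i}-\mathbb EP_X\Big\|\le(dN/y_0)^{CN}n^{-1/2}\le\gamma n^{-1/4},$$
provided the constant in the theorem is large enough. So the norm is at most $\gamma$ with probability at least $1-n^{-1/4}$. This event does not depend on $\tilde{\mathbb E}$.

Every monomial in $(b,v)$ has square $\preceq1$, so its pseudo-expectation lies in $[-1,1]$. On the event above, Step 3 and (11) show that every pseudo-expectation for (2) satisfies
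$$\tilde{\mathbb E}\Big[\frac1n\sum_iz_i|v|^2\Big]\le\tilde{\mathbb E}\Big[\frac1n\sum_iP_{x_i}\Big]\le C\gamma\le\varepsilon.\qquad\square$$

### A.3 Proofs of Theorem 4.1 and Corollary 4.2

With probability at least $1-\alpha/1000$, the sample $I$ has the following properties.

- **(G0)** Every set defined by one quadratic inequality has empirical frequency within $Cd|I|^{-1/4}$ of its $\nu$-measure.
- **(G1)** $\mathbb E_I(f-\mathbb E_\nu f)^2\le2\operatorname{Var}_\nu f$ for every polynomial $f$ of degree at most two.
- **(G2)** $\mathbb E_J\ell^2\ge c_0\,\mathbb E_\nu\ell^2$ for every affine $\ell$ and every $J\subset I$ with $|J|\ge|I|/4$.
- **(G3)** In isotropic coordinates for $\nu$, the conclusion of Theorem 3.1 holds for $I$ with $\varepsilon_0$.

Property (G0) is the Vapnik–Chervonenkis inequality for a class of dimension $O(d^2)$. For (G1), take an orthonormal basis of the centred quadratics in $L^2(\nu)$. By (F3), its empirical Gram matrix has expected squared Frobenius distance $O(d^4/|I|)$ from the identity. For (G2), (F2) and (G0) show that $|\ell|\le c\|\ell\|_2$ at no more than $|I|/8$ sample points, so $|\ell|>c\|\ell\|_2$ on at least half of $J$.

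Fix such a sample and any admissible input. We analyse one run.

*Length of a run.* Every round that does not stop the run deletes a point. A split deletes at least $\alpha n/16$ points, so there are at most $16/\alpha$ splits.

In a cut, $\ell(x)=\langle e,x\rangle$ has mean zero, variance one and fourth moment at most $1+H$ on $T$. Hölder's inequality gives $\mathbb E_T|\ell|\ge4h$, so $\mathbb E_T\ell_+\ge2h$. By Cauchy–Schwarz, at least an $h^2$ fraction of $T$ satisfies $\ell\ge h$. The same holds for $\ell\le-h$. So there are at most $4/(\alpha h^2)$ cuts. The total number of splits and cuts is at most $J_0=16/\alpha+4/(\alpha h^2)\le\alpha^{-C}$. The bounds on the running time and the length of the list follow.

*An invariant.* Call $T$ *live* if $|T\cap I|\ge|I|/4$. For live $T$, (G2) gives
$$\mathbb E_\nu\ell^2\le B\,\mathbb E_T\ell^2\qquad\text{for all affine }\ell.\tag{12}$$
In particular, $T$ has nonsingular covariance. Work in its isotropic coordinates, and let $\mu$ and $\Sigma$ be the mean and covariance of $\nu$ there. Then $\Sigma+\mu\mu^\top\le B\,\mathrm{Id}$. For $f(x)=x^\top Ax$ with $A$ symmetric and $\|A\|_F=1$, (F1) and (G1) give
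$$\mathbb E_I(f-\mathbb E_\nu f)^2\le8\psi\,\mathbb E_\nu[x^\top A\Sigma Ax]\le V.\tag{13}$$

*Success.* Say that the run *succeeds* if it records a live $T$ for which $\Sigma\ge(\delta^2/16)\mathrm{Id}$. In that case put $J=T\cap I$. For every $f$ as in (13), Cauchy–Schwarz gives
$$|\mathbb E_\nu f-\mathbb E_Tf|\le|\mathbb E_\nu f-\mathbb E_Jf|+|\mathbb E_Jf-\mathbb E_Tf|\le2\sqrt V+2\sqrt{H/\alpha}.$$
Together with $|\mu|^2\le B$, this gives $\|M(\nu)-\mathrm{Id}\|_F\le\alpha^{-C}$. For $\ell(x)=u_0+\langle u,x\rangle$ we also have
$$u_0^2+|u|^2\le2(\mathbb E_\nu\ell)^2+3B|u|^2\le48B\delta^{-2}\,\mathbb E_\nu\ell^2 .$$
So $\nu$ is $\alpha^{-C}$-close to the recorded Gaussian.

It remains to bound the probability of success from below. We consider each kind of step from a live $T$, assuming the run has not yet succeeded.

*Splits.* Since $q-p>R_0$, one of the two half-lines $(-\infty,p]$ and $[q,\infty)$ is at distance at least $R_0/2$ from $\mathbb E_\nu f$. Call the split *good* if it deletes such a side. This has probability at least $1/2$. By (13), a good split deletes at most $4V|I|/R_0^2$ points of $I$. All good splits together therefore delete at most $|I|/16$ of them.

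*Filters.* By (13), at least $3|I|/16$ points of $T\cap I$ satisfy $|f-\mathbb E_\nu f|\le4\sqrt V$. Fewer than $\alpha n/8$ points of $T$ have $f\notin[p,q]$. Hence $|\mathbb E_\nu f-p|\le R_0+4\sqrt V\le2R_0$, and
$$\sum_{x\in I}(f(x)-p)^2\le10R_0^2|I|,\qquad\sum_{x\in T}(f(x)-p)^2\ge\frac{\alpha nH}4 .$$
The deleted point belongs to $I$ with probability at most $40R_0^2|I|/(\alpha nH)=|I|/(16n)$.

*Cuts.* Since the set just recorded is not a success, some unit vector $u^*$ has $\langle\Sigma u^*,u^*\rangle<\delta^2/16$. By (G1), at most $|I|/8$ points of $I$ satisfy $|\langle u^*,x-\mu\rangle|>\delta$. So (3) has a real solution with $u=u^*$, $u_0=-\langle u^*,\mu\rangle$, and $z=z^*$ supported on $T\cap I$. In particular, the program is feasible. The vector $\bar z$ has least norm in a convex set containing $z^*$, so
$$\sum_{x\in T\cap I}\bar z_x\ge\langle\bar z,z^*\rangle\ge|\bar z|^2\ge m^2/n .\tag{14}$$
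Thus $x_*\in I$ with probability at least $m/n\ge\alpha/8$.

Now substitute
$$v=\frac{\Sigma^{1/2}u}{2\sqrt B},\qquad b=\frac{u_0+\langle u,\mu\rangle}{2\sqrt B},\qquad z_x=0\ \text{ for }x\in I\setminus T.$$
Since $\Sigma\le B\,\mathrm{Id}$ and $|\mu|^2\le B$, the constraints (3) imply those of (2) for the points $\Sigma^{-1/2}(x-\mu)$, $x\in I$, with no increase in degree. Property (G3) is invariant under rotations, so it applies and gives
$$\sum_{x\in T\cap I}\tilde{\mathbb E}\big[z_x\langle\Sigma u,u\rangle\big]\le4B\varepsilon_0n .$$
Dividing by (14), the conditional mean of $\langle\Sigma e,e\rangle$ given $x_*\in I$ is at most $256B\varepsilon_0/\alpha^2$.

Call the cut *good* if $\langle\Sigma e,e\rangle\le512B\varepsilon_0/\alpha^2$ and the deleted halfspace is at distance at least $h$ from $\mu$. By Markov's inequality, this has probability at least $\alpha/32$. By (G1), a good cut deletes at most $1024B\varepsilon_0|I|/(\alpha h)^2$ points of $I$. By the choice of $\varepsilon_0$, all good cuts together delete at most $|I|/16$ of them.

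*Conclusion.* Consider a guided run, in which each split and cut is drawn conditionally on being good. Stop it when it succeeds or when $T$ ceases to be live. One of these must occur, because an unsuccessful round from a live $T$ deletes a point and does not stop the run.

Initially $|T\cap I|\ge|I|/2$. So $T$ ceases to be live only if the filters delete more than $|I|/8$ points of $I$. There are at most $n$ filters, and in expectation they delete at most $|I|/16$ such points. By Markov's inequality, the guided run succeeds with probability at least $1/2$.

Each trajectory of the guided run has, in the actual run, at least $(\alpha/32)^{J_0}$ times its guided probability. So an actual run succeeds with probability at least $\frac12(\alpha/32)^{J_0}$. With $\lceil\exp(\alpha^{-C})\rceil$ independent runs, the probability that all of them fail is at most $\alpha/1000$. This proves Theorem 4.1. $\square$

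*Proof of Corollary 4.2.* The measure $\nu$ is log-concave. Suppose it is $r$-close to $M$. Let $\ell_\theta(x,y)=y-\langle\theta,x\rangle$, and let $\hat\theta$ minimize $\mathbb E_M\ell_{\hat\theta}^2$. Then
$$\sigma^2+\mathbb E\langle\hat\theta-\theta,X\rangle^2=\mathbb E_\nu\ell_{\hat\theta}^2\le2r\,\mathbb E_M\ell_{\hat\theta}^2\le2r\,\mathbb E_M\ell_\theta^2\le2r^2\sigma^2.\qquad\square$$

### A.4 Proof of Lemma 5.1

Choose a basis $\ell_0,\dots,\ell_d$ of the affine functions in which
$$M=\tfrac12\operatorname{diag}(1+a_j),\qquad M'=\tfrac12\operatorname{diag}(1-a_j),\qquad|a_j|<1 .$$
Put $t_j=\log\frac{1+a_j}{1-a_j}$. Then $\rho(M,M')^2=\sum_jt_j^2$ and
$$|a_j|=\tanh(|t_j|/2)\ge|t_j|/(2+|t_j|).$$
Let $t_*=C_2(s+\log r)$, with $C_2$ sufficiently large.

Suppose first that some $|t_j|\ge t_*$. By symmetry we may assume $t_j\le-t_*$. A multiple $\ell$ of $\ell_j$ then has $\mathbb E_M\ell^2\le e^{-t_*/2}$ and $\mathbb E_{M'}\ell^2\ge e^{t_*/2}$. Take $E=\{\ell^2\le1\}$. If $\nu$ is $r$-close to $M$, Markov's inequality gives $\nu(E^c)\le2re^{-t_*/2}$. If $\nu$ is $r$-close to $M'$, (F2) gives $\nu(E)\le C\sqrt r\,e^{-t_*/4}$. Both bounds are at most $e^{-s}$.

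Otherwise the vector $a=(a_j)$ satisfies $|a|\ge R/(2+t_*)\ge C_3rs^2$, where $C_3$ can be made as large as we wish by the choice of $C$. Put
$$f=\sum_ja_j(\ell_j^2-\tfrac12),\qquad E=\{f\ge0\}.$$
Then $\mathbb E_Mf=|a|^2/2=-\mathbb E_{M'}f$. Let $\nu$ be $r$-close to $M$. In this basis $M\le\mathrm{Id}$, so
$$|\mathbb E_\nu f-\mathbb E_Mf|\le r|a|,\qquad M(\nu)\le2r\,\mathrm{Id}.$$
As in (13), (F1) gives $\operatorname{Var}_\nu f\le16\psi r^2|a|^2$. Thus $\big\|f-|a|^2/2\big\|_2\le Cr|a|$, and (F3) gives $\nu(E^c)\le e^{-s}$. The argument for $M'$ is symmetric. $\square$

### A.5 Proofs of Theorem 5.2 and Corollary 5.3

Let $I_k$ be the points drawn from $\nu_k$ before corruption. Given the component labels, these are i.i.d. samples. Since $K\le1/\alpha$, a Chernoff bound and Theorem 4.1 with parameter $\alpha/2$ show that, with probability at least $0.99$, the following hold for every $k$:

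- $|I_k|\ge0.9\alpha n$, so at least half of $I_k$ remains in the input;
- $I_k$ satisfies (G0);
- $\nu_k$ is $r$-close to a listed Gaussian $G_k^*$.

We work on this event. Since $r$ and $\log L$ are at most $\alpha^{-C}$, we can choose the constant in the theorem so that $\Delta\ge6R+2r^2$. The triangle inequality then gives
$$\rho(G_j^*,G_k^*)>6R\qquad(j\ne k).\tag{15}$$

Let $N_k$ be the set of points at which $G_k^*$ is beaten. It is a union of at most $L$ sets defined by quadratic inequalities. By Lemma 5.1,
$$\nu_k(N_k)\le Le^{-s}=\alpha\varepsilon/20 .$$
Property (G0) is uniform over such sets, so it applies even though the list depends on the data. With the lower bound on $n$, it gives $|I_k\cap N_k|\le\alpha|I_k|/10$.

If $x\notin N_k$, then $G_k^*$ is unbeaten at $x$ and beats every listed Gaussian farther than $R$ from it. Hence $g(x)$ is defined, and
$$\rho(g(x),G_k^*)\le R\qquad(x\notin N_k).\tag{16}$$

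Call an input point *stray* if it was inserted by the adversary or belongs to some $I_k\cap N_k$. There are at most $\alpha n/5$ stray points. Each $I_k$ contributes at least $0.7\alpha n$ input points that are not stray, so (16) shows that $G_k^*$ is heavy. Conversely, the ball of radius $R$ around a heavy Gaussian contains the vote of a point that is not stray. That Gaussian is therefore within $2R$ of some $G_k^*$.

Single linkage joins each heavy Gaussian to such a $G_k^*$. By (15), heavy Gaussians attached to different indices are more than $2R$ apart. So there are exactly $K$ groups, one containing each $G_k^*$.

If $x\notin N_k$, then $g(x)$ is within $R$ of group $k$ and farther than $3R$ from every other group. Thus $\hat c(x)=k$, and $\nu_k(\hat c\ne k)\le\nu_k(N_k)\le\varepsilon$. The tests and the grouping take time polynomial in $n$, $d$ and $L$. This proves Theorem 5.2. $\square$

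*Proof of Corollary 5.3.* Construct $\Omega$ with $\varepsilon=1/2$, and let $\nu$ be $r$-close to the listed Gaussian $G^*$. The argument for (16) shows that at least $(1-\alpha/10)|I|$ input points vote within distance $R$ of $G^*$. So $G^*$ is heavy.

Return a maximal set of heavy Gaussians with pairwise distances greater than $2R$. Their balls of radius $R$ are disjoint and each has mass at least $\alpha/2$, so there are at most $2/\alpha$ of them. By maximality, one of them is within $2R$ of $G^*$, and hence within $2R+r^2\le\alpha^{-C}$ of $M(\nu)$. $\square$
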